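# The Calabi–Yau equation on symplectic four-manifolds: unconditional estimates, existence and partial regularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Donaldson conjectured $C^\infty$ a priori estimates for the Calabi–Yau equation on a closed four-manifold whose almost complex structure $J$ is tamed by a symplectic form. We prove, for every such $J$, an $L^{1+p}$ estimate and smooth compactness of solutions outside a closed set of Hausdorff dimension less than four. When $b^+=1$, the equation always has a unique weak solution, and it is smooth outside such a set. We prove the full conjecture, for all volume forms, near every integrable structure, and on the Kodaira–Thurston manifold with no symmetry assumption on the volume form.

## 1. Introduction

Let $(M,\Omega)$ be a closed connected symplectic four-manifold. Let $J$ be an almost complex structure tamed by $\Omega$, and $\sigma$ a smooth positive volume form with $\int\sigma=\int\Omega^2$. The Calabi–Yau equation asks for a $J$-compatible symplectic form $\theta$ with
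$$[\theta]=[\Omega],\qquad \theta^2=\sigma. \tag{CY}$$
Yau [Y] solved it in the Kähler case. Donaldson [D] conjectured that solutions always satisfy uniform $C^\infty$ bounds; see also [TW1]. Throughout, *uniform* means locally uniform in the data $(J,\Omega,\sigma)$ for the $C^\infty$ topology.

### Previous results

For general $J$, the known estimates are conditional on a bound for an "almost Kähler potential" $\varphi$. Weinkove [W] required an $L^\infty$ bound, and Tosatti–Weinkove–Yau [TWY] an exponential integral bound. Tosatti–Weinkove [TW3] reduced this to a bound on the measure of one superlevel set; see also [GP, T].

The full estimates were known in three non-integrable situations:

* when the Nijenhuis tensor is smaller than a threshold that depends on $\sigma$ [W];
* under a curvature condition, which holds near the Fubini–Study structure [TWY];
* on the Kodaira–Thurston manifold and related torus bundles, for $\sigma$ invariant under $T^2$ [TW2, FLSV] or, on the Kodaira–Thurston manifold, under $S^1$ [BFV, TW3].

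One intended application of the conjecture, that taming implies compatibility, was recently proved by a different method [O], which does not address (CY). Solvability of (CY) is listed as an open question in [WZZZ].

### New results

Write $d^cu=J\,du=-du\circ J$.

**Theorem A.** *Let $J$ be any almost complex structure tamed by $\Omega$.*

1. *There are $p,\beta>0$, depending only on $(J,\Omega)$, and a uniform $C$, such that every solution of (CY) can be written $\theta=\Omega+d(d^cu+a)$ with*
$$\|\theta\|_{L^{1+p}}+\|u\|_{C^\beta}+\|a\|_{C^\beta}\le C.$$
2. *Let $\theta_k$ solve (CY) for data converging smoothly to $(J,\Omega,\sigma)$. Then a subsequence converges in $L^1(M)$ and in $C^\infty_{\rm loc}(M\setminus\Sigma)$, where $\Sigma$ is closed and has Hausdorff dimension less than $4$.*
3. *Suppose $b^+(M)=1$. For every $\sigma$ there is a unique closed nonnegative $(1,1)$-form $\theta\in[\Omega]$ with $L^1$ coefficients and $\theta^2=\sigma$ almost everywhere. It satisfies the bounds in (1). It is a smooth $J$-compatible symplectic form outside a closed set of Hausdorff dimension less than $4$.*

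**Theorem B.** *Let $J_0$ be integrable and tamed by $\Omega_0$. There is a $C^\infty$ neighbourhood $\mathcal U$ of $(J_0,\Omega_0)$ such that Donaldson's conjecture holds for all $(J,\Omega)\in\mathcal U$ and all $\sigma$.*

*Moreover, let $\omega_0$ be a Kähler form for $J_0$, and let $H\subset H^2(M;\mathbb R)$ be the space of its self-dual harmonic forms. For every $J$ in a neighbourhood of $J_0$, the map $\theta\mapsto\theta^2$ is a bijection from $J$-compatible symplectic forms with class in $H$ onto smooth positive volume forms.*

The neighbourhoods do not depend on $\sigma$, so Theorem B does not follow from Yau's theorem and the implicit function theorem.

**Theorem C.** *On the Kodaira–Thurston manifold, Donaldson's conjecture holds for every left-invariant pair $(J,\Omega)$ and every $\sigma$. If $\Omega$ is compatible with $J$, then (CY) has a unique smooth solution for every $\sigma$.*

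This removes the symmetry hypothesis from [TW3, Theorem 1.2].

We do not prove that $\Sigma$ is always empty, so the conjecture remains open in full generality. By Proposition 5.2, what remains is to raise the exponent $1+p$ above $2$.

### Method

We do not estimate $\varphi$. The key step is a $dd^c$-lemma with *bounded* error: $\theta=\Omega+d(d^cu+a)$ with $|a|\le C$. The form $a$ is given by an integral with the same critical singularity as the Green function. Its kernel, however, has a cancellation along every complex line. Existence comes from a uniformly elliptic regularization that preserves the Aubin–Yau inequality, so we treat (CY) and its regularization together.

## 2. The regularized equation

Let $(J,\omega)$ be an almost Hermitian structure in dimension four, and put $dV=\omega^2/2$. Functions are integrated against $dV$. Let $\theta$ be a smooth closed real $(1,1)$-form with eigenvalues $\lambda_1,\lambda_2$, and put $t=\lambda_1+\lambda_2$. For $0\le\varepsilon\le1/100$ we consider
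$$\lambda_1\lambda_2+\varepsilon t^2=e^F,\qquad t>0. \tag{2.1}$$
For $\varepsilon=0$ this says $\theta^2=e^F\omega^2$. Constants $C,c>0$ are uniform in $(J,\omega,F)$ and independent of $\varepsilon$.

Set $f=\log t$ and $\hat\theta=\theta+2\varepsilon t\omega$, with eigenvalues $\mu_i=\lambda_i+2\varepsilon t$. Equation (2.1) gives $t\ge c$ and $\lambda_i\ge-\varepsilon t$. Hence
$$\max(|\lambda_i|,\varepsilon t)\le\mu_i\le2t,\qquad \mu_1\mu_2=e^F+\varepsilon(1+4\varepsilon)t^2,\qquad\theta\wedge\hat\theta=2e^FdV .$$
Define an inner product on $1$-forms, and an operator on functions, by
$$\langle\xi,\xi'\rangle_\theta\,dV=\xi\wedge J\xi'\wedge\hat\theta,\qquad \mathcal Lh\,dV=d(d^ch\wedge\hat\theta).$$
Then $\int\eta\,\mathcal Lh=-\int\langle d\eta,dh\rangle_\theta$ for compactly supported $\eta$, and
$$\max(\varepsilon t,c/t)|\xi|^2\le|\xi|^2_\theta\le2t|\xi|^2,\qquad |\xi\wedge\xi'\wedge\theta|,\ |\xi\wedge\xi'\wedge\hat\theta|\le|\xi|_\theta|\xi'|_\theta. \tag{2.2}$$

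For $\varepsilon=0$, the next lemma is the Aubin–Yau inequality in the form proved in [TWY].

**Lemma 2.1.** *We have $\mathcal Lf\ge\frac\varepsilon8t|df|^2-At-C$, where $A$ depends only on $(J,\omega)$.*

*Proof.* Fix $x$ and suppose first that $d\omega(x)=0$. Use the canonical Hermitian connection. Its torsion has no $(1,1)$ part, and its $(2,0)$ part $T$ vanishes where $d\omega$ does. The $(2,1)$ component of $d\theta=0$ reads
$$\theta_{i\bar jk}-\theta_{k\bar ji}=T*\theta. \tag{2.3}$$
The Nijenhuis tensor does not appear, because $\theta$ has type $(1,1)$. Apply (2.3), commute two derivatives of opposite type, and apply the conjugate of (2.3). This gives $\sum_k\theta_{j\bar jk\bar k}=t_{j\bar j}+O(t)$ at $x$.

Take a unitary frame diagonalizing $\theta$ at $x$. Write (2.1) as $(\frac12+\varepsilon)t^2-\frac12\sum|\theta_{i\bar j}|^2=\phi$, where $\phi=e^F$. Differentiating once and twice gives
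$$\mu_2\theta_{1\bar1k}+\mu_1\theta_{2\bar2k}=\phi_k,$$
$$\tfrac12\mathcal Lt=\mu_2t_{1\bar1}+\mu_1t_{2\bar2}+2\varepsilon\sum|t_k|^2=\sum|\theta_{i\bar jk}|^2-\sum|t_k|^2+\sum\phi_{k\bar k}+O(t^2).$$
For $\{k,l\}=\{1,2\}$, put $X_k=\theta_{k\bar kk}$ and $Y_k=\theta_{l\bar lk}=\theta_{k\bar ll}$. Then $t_k=X_k+Y_k$ and $\phi_k=\mu_lX_k+\mu_kY_k$, and
$$\frac t2\,\mathcal Lf\ge\sum_k\Big(|Y_k|^2-2\operatorname{Re}X_k\bar Y_k-\frac{\mu_l}t|t_k|^2+\phi_{k\bar k}\Big)-O(t^2). \tag{2.4}$$
With $r=\mu_l/\mu_k$ we have
$$|Y_k|^2-2\operatorname{Re}X_k\bar Y_k+\frac{8|\phi_k|^2}{\mu_1\mu_2}=8r|X_k|^2+14\operatorname{Re}X_k\bar Y_k+\Big(1+\frac8r\Big)|Y_k|^2 .$$
For fixed $t_k$, the minimum of the right side is $\kappa|t_k|^2$, where
$$\kappa=\frac{r(8r+15)}{8r^2-13r+8}=\frac r{1+r}+\frac{r(36r+7)}{(1+r)(8r^2-13r+8)}\ge\frac r{1+r}+\frac r{(1+r)^2}\Big(\frac{4r}{1+r}+\frac12\Big).$$
Now $r/(1+r)^2\ge\varepsilon/(1+4\varepsilon)$ and $\mu_l/t=(1+4\varepsilon)r/(1+r)$. So $\kappa\ge\mu_l/t+\varepsilon/4$, and (2.4) gives the lemma with $\varepsilon/4$ in place of $\varepsilon/8$. The $O(t^2)$ term does not involve $F$.

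In general $d\omega=\vartheta\wedge\omega$ for a $1$-form $\vartheta$. Replace $\omega$ by $e^h\omega$, where $h(x)=0$ and $dh(x)=-\vartheta(x)$. This leaves $\hat\theta$ unchanged and replaces $f,F$ by $f-h,F-2h$. Since $\mathcal Lh=O(t+\varepsilon t|df|)$, the lemma follows. ∎

Testing Lemma 2.1 against $\chi^2t^q$, with $q>0$ and $\chi$ a cutoff, gives
$$\int\chi^2t^q|df|^2_\theta\le C_q\int(\chi^2+|d\chi|^2)\,t^{q+1}. \tag{2.5}$$
On a closed manifold with $\chi=1$, one can take $C_q=C/q$.

**Lemma 2.2.** *If $t\le K$ on a ball, then all derivatives of $\theta$ are bounded on smaller balls in terms of $K$ and the data.*

*Proof.* This is the Evans–Krylov argument. Let $q$ be the Lorentzian bilinear form on Hermitian matrices with $q(S,S)=\det S+\varepsilon(\operatorname{tr}S)^2$. In a local unitary frame, choose finitely many constant positive forms $\omega_i$ such that $\hat\theta=\sum b_i\omega_i$ with $c\le b_i\le C$. Put $w_i=\theta\wedge\omega_i/dV$.

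Since $q(\theta,\nabla_e\theta)=O(1)$ for unit vectors $e$, we have $q(\nabla_e\theta,\nabla_e\theta)\le C-c|\nabla_e\theta|^2$. Differentiate (2.1) twice, trace with $\omega_i$, and commute derivatives using (2.3). This gives
$$dd^cw_i\wedge\hat\theta/dV\ge c|\nabla\theta|^2-C(1+|\nabla\theta|)\ge-C .$$
The reverse Cauchy–Schwarz inequality for $q$ gives
$$\sum b_i(y)\big(w_i(y)-w_i(x)\big)\le C|x-y|.$$
These two inequalities are the inputs of the weak Harnack argument in [GT, §17.4], which bounds $\theta$ in $C^\alpha$.

Locally write $\theta=d\lambda$ with $d^*\lambda=0$. The equations form a first-order system for $\lambda$. Its linearization is the elliptic operator $d^+\oplus d^*$, with $d^+$ taken for the metric of $\hat\theta$. Schauder estimates finish the proof. ∎

Around a point $x$ we use coordinates $z\in\mathbb C^2$ in which $(J,\omega)$ is standard at $z=0$. The operators $\partial,\bar\partial$ always refer to the constant structure of $\mathbb C^2$. Pulling $\hat\theta$ back by a bundle map $I+O(|z|)$ that intertwines the two structures gives
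$$\theta=\theta'+O\big((|z|+\varepsilon)t\big), \tag{2.6}$$
where $\theta'$ is a positive $(1,1)$-form for the constant structure.

**Lemma 2.3.** *For $0<\tau\le1$ there are $r_\tau,C_\tau$, independent of $F$, such that if $\varepsilon\le r_\tau$ and $\eta$ is supported in $\{|z|<r_\tau\}$, then*
$$\int\eta^2|z|^{\tau-2}\,t\le C_\tau\int|d\eta|^2_\theta .$$

*Proof.* Let $\varrho=(|z|^2+s^2)^{1/2}$. Both eigenvalues of $i\partial\bar\partial\varrho^\tau$ are comparable to $\varrho^{\tau-2}$. For small $r_\tau$, (2.6), Stokes' theorem and (2.2) give
$$c_\tau\int\eta^2\varrho^{\tau-2}t\le\int\eta^2\,i\partial\bar\partial\varrho^\tau\wedge\theta\le C\int|\eta|\,|d\eta|_\theta\,\varrho^{\tau-1}\sqrt t .$$
Apply Cauchy–Schwarz, use $\varrho^{2\tau-2}\le\varrho^{\tau-2}$, and let $s\to0$. ∎

A *unit chart* is the ball $B_4\subset\mathbb R^4$ with data $(J,\omega,F)$ that are uniformly bounded in $C^\infty$, with $\omega$ uniformly positive. Any small coordinate ball becomes a unit chart after a dilation and a common rescaling of $\omega$ and $\theta$. This does not change $t$ or $\varepsilon$.

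**Lemma 2.4.** *In a unit chart, let $\|t\|_{L^{1+p}(B_4)}\le\Lambda$ and $0<\beta<2p/(1+p)$. If $\varepsilon$ is small in terms of $p,\beta$, then*
$$\int_{B_s(y)}t\le C(\Lambda,p,\beta)\,s^{2+\beta}\qquad(y\in B_3,\ s\le\tfrac12).$$

*Proof.* Lemma 2.3 with $\eta=\chi t^{p/2}$, together with (2.5), gives $\int_{B_s(y)}t^{1+p}\le Cs^{2-\tau}$. Hölder's inequality gives the claim with exponent $2+(2p-\tau)/(1+p)$. Take $\tau$ small. ∎

A function $h$ with $\int_{B_s}|h|\le Cs^{2+\beta}$ on all balls is bounded in the Besov space $B^{\beta-2}_{\infty,\infty}$. We therefore have the following fact.

> **(H)** Pseudodifferential operators of order $-2$ map such functions boundedly to $C^\beta$, for $\beta\in(0,2)\setminus\{1\}$.

## 3. A $dd^c$-lemma with bounded error

In the *global setting*, $\omega$ is the $(1,1)$ part of the taming form $\Omega$, and $\theta\in[\Omega]$ solves (2.1) on $M$. Then
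$$\int t=\int\Omega^2,\qquad \varepsilon\int t^2=\int e^F-\tfrac12\int\Omega^2\le C. \tag{3.1}$$

**Lemma 3.1.** *If $\varepsilon>0$, then $\sup t\le C\varepsilon^{-3/2}$. For $\varepsilon$ small, $\int\varepsilon t\operatorname{dist}(x,\cdot)^{-2}\le1$ for all $x$.*

*Proof.* By (2.2) and (2.5), $\int|dt^{m/2}|^2\le Cm\varepsilon^{-1}\int t^m$ for $m\ge2$. The Sobolev inequality gives $\|t\|_{2m}\le(Cm/\varepsilon)^{1/m}\|t\|_m$. Iterating, $\sup t\le C\varepsilon^{-1}\|t\|_2\le C\varepsilon^{-3/2}$.

In the integral, the ball of radius $\varepsilon$ contributes $O(\varepsilon^{3/2})$. By Cauchy–Schwarz and (3.1), its complement contributes $O(\sqrt{\varepsilon\log(1/\varepsilon)})$. ∎

From now on $\varepsilon\ge0$ is small. In the rest of this section the constants do not depend on $F$.

**Lemma 3.2.** *We have $\int_{B_s(x)}t\le Cs^2$. Moreover, let $\chi$ be a fixed cutoff equal to $1$ near $z=0$. For every holomorphic quadratic form $P$,*
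$$\Big|\int\chi\,\frac{P(z)}{|z|^4}\,t\Big|\le C|P|.$$

*Proof.* Lemma 2.3 with $\tau=1$ and Lemma 3.1 give $\int\chi\,(|z|+\varepsilon)|z|^{-2}t\le C$. So in pairing with any $2$-form of size $O(|z|^{-2})$, we may interchange $\theta$ and $\theta'$ at bounded cost.

The first claim is Lelong's argument. Put $\Pi_s=i\partial\bar\partial\log(|z|^2+s^2)\ge0$. Stokes' theorem bounds $\int\chi\,\Pi_s\wedge\theta$, and hence $\int\chi\,\Pi_s\wedge\theta'$. The eigenvalues of $\Pi_s$ are at least $cs^{-2}$ on $B_s$, which proves the claim. By Fatou's lemma, also $\int\chi\,\Pi_0\wedge\theta'\le C$.

Now put $\rho=\log|z|^2$ and $h=P/|z|^2$. The function $h$ is bounded and $\bar\partial h=-h\,\bar\partial\rho$. Therefore
$$\frac{P}{|z|^4}\,i\partial\bar\partial|z|^2=\bar\partial(ih\,\partial\rho)+2h\,\Pi_0 .$$
Wedge with $\chi\theta'$ and integrate. The last term is bounded, since $\Pi_0\wedge\theta'\ge0$. For reasons of type, the other term equals $\int\chi\,d(ih\,\partial\rho)\wedge\theta'$. Replace $\theta'$ by $\theta$ and integrate by parts. There is no contribution from the origin, since $h\,\partial\rho=O(|z|^{-1})$. What remains is supported where $d\chi\ne0$, and is bounded by (3.1). ∎

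Let $N_J$ be the Nijenhuis tensor and $\mathcal M$ the Hardy–Littlewood maximal operator.

**Proposition 3.3.** *We can write $\theta=\Omega+d(d^cu+a)$, where $u$ and $a$ are obtained from $t$ by operators of order $-2$, and*
$$\|a\|_\infty\le C\big(\|N_J\|_{C^k}+\|d\omega\|_{C^0}\big) \tag{3.2}$$
*for a fixed $k$. Moreover $\int u=0$, $u\le C$, $\|u\|_{BMO}\le C$, and $|du|^2\le C\mathcal Mt$.*

*Proof.* The operator $u\mapsto dd^cu\wedge\omega/dV$ is the Laplacian plus a first-order term. By the maximum principle and the Fredholm alternative, there are a unique $u$ and a unique constant $\bar t$ with
$$dd^cu\wedge\omega=(t-\bar t)\,dV,\qquad\int u=0 .$$
Here $\bar t$ is the integral of $t$ against a fixed smooth density, so $|\bar t|\le C$. The map $t\mapsto u$ is a classical pseudodifferential operator with principal symbol $-|\xi|^{-2}$.

The $(0,2)$ part of $dd^cu=-2i\,d\big((du)^{1,0}\big)$ is a contraction of $N_J$ with $(du)^{1,0}$. Write $\mathcal N(du)$ for the $J$-anti-invariant part of $dd^cu$.

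The self-dual forms are spanned by $\omega$ and the anti-invariant forms. In particular $\Omega$ is self-dual, so $d^*\Omega=0$. The exact form $\psi=\theta-\Omega-dd^cu$ has self-dual part
$$\psi^+=\tfrac12\bar t\,\omega-\Omega-\mathcal N(du).$$
Let $G$ be the Green operator of the Hodge Laplacian. Since $\psi$ is closed, $d^*\psi=2d^*\psi^+$. Thus $\psi=da$ with
$$a=2Gd^*\psi^+=\bar t\,Gd^*\omega-2Gd^*\mathcal N(du).$$
The first term is bounded by $C\|d\omega\|_{C^0}$.

The second term is $\mathcal Kt$, where $\mathcal K$ is classical of order $-2$ and depends linearly on $N_J$. Its principal symbol is a constant multiple of $Q_x(\xi)/|\xi|^4$, with $Q_x(\xi)=\iota_{\xi^\sharp}\mathcal N(\xi)$. Contraction of a $(0,2)$-form with $\xi^\sharp$ involves only $(\xi^\sharp)^{0,1}=(\xi^{1,0})^\sharp$. So the $(0,1)$ part of $Q_x$ is complex quadratic in $\xi^{1,0}$, and
$$Q_x(J\xi)=-Q_x(\xi).$$
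Each component of $Q_x$ is thus the real part of a holomorphic quadratic form, and in particular is harmonic. For a harmonic quadratic $Q$ on $\mathbb R^4$, the Fourier transform of $Q(\xi)/|\xi|^4$ is a constant multiple of $Q(z)/|z|^4$ [S1, Ch. III, §3]. Hence the kernel of $\mathcal K$ at $x$ is
$$\mathrm{const}\cdot Q_x(z)|z|^{-4}+O\big(\|N_J\|_{C^k}|z|^{-1}\big).$$
Lemma 3.2 now gives (3.2).

The kernel of $t\mapsto u$ is bounded above, so $u\le C$. Also $|du(x)|\le C\int\operatorname{dist}(x,\cdot)^{-3}t$. Following Hedberg [He], split this integral at distance $s$. Lemma 3.2 gives $|du|\le C(s\mathcal Mt+1/s)$, and optimizing in $s$ gives $|du|^2\le C\mathcal Mt$. The same kernel bound and Lemma 3.2 give $\int_{B_s}|du|\le Cs^3$. The Poincaré inequality then bounds $u$ in $BMO$. ∎

## 4. Higher integrability

**Proposition 4.1.** *In the global setting there are $p,\beta\in(0,1)$, depending only on $(J,\Omega)$, such that for all small $\varepsilon\ge0$,*
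$$\int t^{1+p}+\varepsilon\int t^{2+p}+\|u\|_{C^\beta}+\|a\|_{C^\beta}\le C .$$

*Proof.* For $p,\gamma>0$, put $h=pf-\gamma u$ and $w=e^h=t^pe^{-\gamma u}$. By Stokes' theorem,
$$\int w\,(\Omega-\theta)\wedge\theta=\int dw\wedge(d^cu+a)\wedge\theta .$$
The left side is $\int w(t+2\varepsilon t^2-2e^F)$. Using $\theta=\hat\theta-2\varepsilon t\omega$ and (2.2), we obtain
$$\int w\big(t+2\varepsilon t^2-\langle dh,du\rangle_\theta\big)\le\int w\Big(C+|dh|_\theta\big(\|a\|_\infty\sqrt{2t}+2\sqrt{\varepsilon t}\,|du|\big)\Big).$$
Lemma 2.1 gives
$$\int w\langle dh,df\rangle_\theta\le\int w(At+C).$$
Add $\gamma$ times the first inequality to $p$ times the second. The gradient terms on the left combine to $|dh|^2_\theta$, which absorbs those on the right. We are left with
$$\int w\Big[\big(\gamma-pA-2\gamma^2\|a\|^2_\infty\big)t+2\gamma\varepsilon t^2\Big]\le C_{p,\gamma}\int w+4\gamma^2\varepsilon\int wt|du|^2. \tag{4.1}$$

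By the John–Nirenberg inequality, there is $\gamma_0>0$ such that for $\gamma\le\gamma_0$ the weights $e^{-\gamma u}$ have bounded integral and bounded $A_2$ constant. For $p\le1$, Muckenhoupt's maximal theorem [S2, Ch. V] gives
$$\int wt|du|^2\le C\int(\mathcal Mt)^{2+p}e^{-\gamma u}\le C_1\int wt^2 .$$
Fix $\gamma\le\gamma_0$ with $4\gamma C_1\le1$ and $4\gamma\|a\|_\infty^2\le1$. Then fix $p<1$ with $pA\le\gamma/4$. These choices do not depend on $F$. Now (4.1) gives
$$\int(t^{1+p}+\varepsilon t^{2+p})e^{-\gamma u}\le C\int t^pe^{-\gamma u}.$$
By Young's inequality the left side is at most $C\int e^{-\gamma u}\le C$. Since $u\le C$, the weight can be dropped. The Hölder bounds follow from Lemma 2.4 and (H). ∎

This proves Theorem A(1).

## 5. Two regularity criteria

Both criteria rest on a Hardy inequality with a small constant.

**Lemma 5.1.** *Assume the hypotheses of Lemma 2.4, with $\beta\ne1$. There are $c_0,C$, depending also on $\Lambda,p,\beta$, with the following property. Suppose that $\Theta\ge1$ bounds the average of $t$ over $B_\delta(y)$ for every $y\in B_2$, and that*
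$$\Theta\,(\delta+\delta^\beta+\sqrt\varepsilon)\le c_0 .$$
*Then every Lipschitz function $\eta$ supported in $B_2$ satisfies*
$$\int\eta^2t\le C\Theta\delta^\beta\int\big(|d\eta|_\theta^2+\eta^2|df|^2_\theta\big)+C\Theta\int\eta^2 .$$

*Proof.* **Local potentials.** Extend $(J,\omega)$ from $B_3$ to a torus, with uniform bounds. Take $\zeta\in C_c^\infty(B_3)$ equal to $1$ on $B_{5/2}$. The Hodge decomposition is
$$\zeta\theta=dGd^*(\zeta\theta)+d^*G(d\zeta\wedge\theta)+(\text{harmonic form}).$$
On $B_{9/4}$ the last two terms add up to a closed form with uniform $C^\infty$ bounds. Since $*\theta=t\omega-\theta$,
$$d^*(\zeta\theta)=-d^c(\zeta t)-*(\zeta t\,d\omega-d\zeta\wedge\theta).$$
The operator $Gd^c-d^cG$ has order $-2$, because $G$ has scalar principal symbol. By Lemma 2.4 and (H), on $B_{9/4}$ we get
$$\theta=d(d^cu+a),\qquad u=-G(\zeta t),\qquad\|u\|_{C^\beta}+\|a\|_{C^\beta}\le C .$$

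**Mollification.** A subscript $\delta$ denotes convolution with a radial mollifier $\rho_\delta$. Put $\kappa=\delta^\beta$. Then $\theta-\theta_\delta=d\alpha$, where
$$\alpha=d^cv+b,\qquad v=u-u_\delta,\qquad b=a-a_\delta+J\,du_\delta-(J\,du)_\delta .$$
We claim $|v|+|b|\le C\kappa$. Only the commutator
$$\int\rho_\delta(y)\big(J(x)-J(x-y)\big)\,du(x-y)\,dy$$
needs comment. The Taylor polynomial of $u$ at $x$ of degree $\lfloor\beta\rfloor$ contributes $O(\delta^2)$, since $\rho_\delta$ is even. The remainder contributes $O(\delta^\beta)$, after an integration by parts.

Next, for a unit vector $X$ and $|x-y|\le\delta$, Cauchy–Schwarz for $\hat\theta_y$ gives
$$\theta_y(X,J_xX)\ge\tfrac12\hat\theta_y(X,J_yX)-C(\delta^2+\varepsilon)t(y)\ge\frac c{t(y)}-C(\delta^2+\varepsilon)t(y). \tag{5.1}$$
Average over $y$ and use Jensen's inequality. If $c_0$ is small, then $\theta_\delta(X,JX)\ge c/\Theta$. Hence $\theta_\delta\wedge\hat\theta\ge(c/\Theta)\,t\,dV$.

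**The inequality.** Let $W=\eta^2e^{-v/\kappa}$, which is comparable to $\eta^2$. Stokes' theorem gives
$$\int W(\theta_\delta-\theta)\wedge\hat\theta=\int dW\wedge\alpha\wedge\hat\theta-\int W\alpha\wedge d\hat\theta .$$
On the right we use
$$dv\wedge\alpha\wedge\hat\theta/dV=\langle\alpha-b,\alpha\rangle_\theta\ge\tfrac12|\alpha|_\theta^2-\tfrac12|b|_\theta^2,\qquad|\alpha\wedge d\hat\theta|\le C|\alpha|_\theta\big(|df|_\theta+\sqrt t\big).$$
The resulting term $-W|\alpha|^2_\theta/(2\kappa)$ absorbs the terms linear in $|\alpha|_\theta$. Since $|b|^2_\theta\le C\kappa^2t$ and $\theta\wedge\hat\theta=2e^FdV$, we obtain
$$\frac c\Theta\int\eta^2t\le C\int\eta^2+C\kappa\int\big(|d\eta|^2_\theta+\eta^2|df|^2_\theta+\eta^2t\big).$$
The last term is absorbed because $\Theta\kappa\le c_0$. ∎

The exponent in the next result matches the Błocki–Dinew theorem for the complex Monge–Ampère equation [BD].

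**Proposition 5.2.** *For solutions of (CY), a uniform bound on $\|t\|_{L^q}$ for some $q>2$ implies uniform $C^\infty$ bounds.*

*Proof.* Lemma 2.4 now holds with some $\beta>1$. So Lemma 5.1 applies with $\Theta=C\delta^{\beta-2}$, for all small $\delta$. Take a fixed partition $\sum\chi_i^2=1$ and $\eta=\chi_it^2$. With (2.5) this gives
$$\int t^5\le C\delta^{2\beta-2}\int t^5+C_\delta\int t^4 ,$$
so $\|t\|_5\le C$.

By (2.2) and (2.5), $\int|dt^{(m-2)/2}|^2\le Cm\int t^m$ for $m\ge5$. Thus $\|t\|_{2m-4}^{m-2}\le Cm\|t\|_m^m$. Iterating along $m_j=4+2^j$ bounds $\sup t$, since $\prod m_j/(m_j-2)$ and $\sum m_j^{-1}\log m_j$ converge. Now apply Lemma 2.2. ∎

**Proposition 5.3.** *Given $p\in(0,1)$ and $K\ge1$, there are $e_0>0$ and $C_K$ with the following property. If $\theta$ solves (2.1) on $B_r(x)$, with $r,\varepsilon\le e_0$ and*
$$r^{-4}\int_{B_r(x)\cap\{t>K\}}t^{1+p}\le e_0,$$
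*then $t(x)\le C_K$.*

*Proof.* Constants may depend on $K$ and $p$. For $\psi=A'|z|^2$ and $|z|$ small,
$$\mathcal L\psi\ge cA't-CA'|z|\,\varepsilon t\,(1+|df|).$$
Choose $A'$ large and then $e_0$ small. By Lemma 2.1, $\mathcal L(f+\psi)\ge0$ on $B_r(x)$, and also $0\le\psi\le\log2$ there. So $w=(te^\psi)^{p/2}$ satisfies $\mathcal Lw\ge0$.

We run a De Giorgi iteration on balls shrinking to $x$. Put
$$r_j=4^{-j}r,\qquad k_j=(2K)^{p/2}+1-2^{-j},\qquad E_j=r_j^{-4}\int_{B_{r_j}(x)}(w-k_j)_+^2\,t .$$
We show that $E_j\le8^{-j}\delta^4$ for a suitable fixed $\delta$. Since $E_0\le2e_0$, the case $j=0$ holds when $e_0$ is small.

Assume the bound for $j$, and rescale $B_{r_j}(x)$ to a unit chart $B_4$. Pointwise, $t^{1+p}\le C+4(w-k_j)_+^2t$. So Lemma 5.1 applies, with a fixed $\beta$ and with $\Lambda,\Theta\le C$, provided $\delta$ and $e_0$ are small.

Take $\eta=\chi(w-k_{j+1})_+$, where $\chi\in C_c^\infty(B_2)$ equals $1$ on $B_1$. Since $\mathcal Lw\ge0$, we have $\int\chi^2|d(w-k_{j+1})_+|_\theta^2\le CE_j$. As $df=\frac2p\frac{dw}w-d\psi$, Lemma 5.1 gives
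$$\int\eta^2t\le C\delta^\beta E_j+C_2\int\eta^2 .$$
Fix $k^*>\sup k_j$ such that $w\ge k^*$ implies $t\ge2C_2$. The part of the last integral where $w\ge k^*$ is absorbed on the left. The rest is at most $C_2\int\tilde\eta^2$, where $\tilde\eta=\chi(\min(w,k^*)-k_{j+1})_+$.

Where $w<k^*$, the norms $|\cdot|$ and $|\cdot|_\theta$ are comparable. Hence $\int|d\tilde\eta|^2\le CE_j$. Also $|\{w>k_{j+1}\}|\le C4^jE_j\le C\delta^4$. The Hölder and Sobolev inequalities give $\int\tilde\eta^2\le C\delta^2E_j$. Therefore
$$E_{j+1}\le C(\delta^\beta+\delta^2)E_j\le E_j/8$$
for small $\delta$. So $E_j\to0$, and by continuity $w(x)\le\sup k_j$. ∎

## 6. Proof of Theorem A(2) and A(3)

### Compactness

Let $\theta_k$ be solutions in the global setting, with smoothly convergent data and $\varepsilon_k\to0$. We allow $\varepsilon_k=0$. Take $p$ from Proposition 4.1 and put $m=1+p/2$. By (2.2) and (2.5),
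$$\int|df_k|\le C\Big(\int t_k^p|df_k|_{\theta_k}^2\Big)^{1/2}\Big(\int t_k^{1-p}\Big)^{1/2}\le C .$$
After passing to a subsequence, $f_k$ converges almost everywhere. By Proposition 4.1, $t_k^m$ then converges in $L^1$ to a function $U$.

For real $A_1,A_2$ we have $|e^{mA_1}-e^{mA_2}|\le m(e^{mA_1}+e^{mA_2})\min(1,|A_1-A_2|)$. With Hölder's inequality this gives, in charts,
$$\|U(\cdot+y)-U\|_{L^1}\le C|y|^s,\qquad s=\frac p{2+2p}.$$
Let $s'<s$. Call a dyadic cube of side $2^{-j}$ bad if the mean oscillation of $U$ on its fivefold enlargement exceeds $2^{-j(s-s')}$. There are $O(2^{j(4-s')})$ bad cubes of that size. A point lying in only finitely many bad cubes is a Lebesgue point. So the non-Lebesgue points of $U$ have Hausdorff dimension at most $4-s$.

Let $x$ be a Lebesgue point with value $L$, and define $K$ by $K^m=2L+1$. Then
$$\int_{B_{2r}(x)\cap\{t_k>K\}}t_k^m\le2\int_{B_{2r}(x)}|t_k^m-L| .$$
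Choose $r$ small and then $k$ large. Proposition 5.3, with exponent $p/2$, bounds $t_k$ uniformly near $x$.

Let $\Sigma$ be the set of points with no neighbourhood on which the $t_k$ are uniformly bounded. It is closed and has dimension at most $4-s$. By Lemma 2.2, a further subsequence converges smoothly off $\Sigma$. By Proposition 4.1 it also converges in $L^1(M)$. This proves (2).

### Existence

We use the following observation of Donaldson [D].

> **(D)** Let $H\subset H^2(M;\mathbb R)$ be a maximal positive subspace. For any metric, $\psi\mapsto\psi^+$ is an isomorphism from closed forms with class in $H$ onto self-dual forms, in Hölder spaces.

Indeed, the map is injective because $\int\psi^2\ge0$, and it has index zero by Hodge theory.

Let $b^+=1$, write $\sigma=e^F\omega^2$, and fix a small $\varepsilon>0$. Join an $\Omega$-compatible structure $J_0$ to $J_1=J$ by a path $J_s$ of structures tamed by $\Omega$. With respect to $J_s$ and the $(1,1)$ part of $\Omega$, we seek a closed $(1,1)$-form $\theta\in[\Omega]$ and a constant $\ell$ with
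$$\lambda_1\lambda_2+\varepsilon t^2=e^{sF+\ell},\qquad t>0 .$$
At $s=0$ we take $\theta=\Omega$.

The linearization sends an exact form $\dot\theta$ and a number $\dot\ell$ to the self-dual part of $\dot\theta-\frac12\dot\ell\,\theta$, for the metric of $\hat\theta$. By (D) with $H=\mathbb R[\Omega]$, solvability is open in $s$.

The identities in (3.1) bound $\ell$ from below and, since $t\ge ce^{\ell/2}$, from above. Lemmas 3.1 and 2.2 then show that solvability is closed.

We obtain solutions $(\theta_\varepsilon,\ell_\varepsilon)$ at $s=1$, with $\ell_\varepsilon$ bounded. Proposition 4.1 and Hölder's inequality give $\varepsilon\int t^2\to0$. So $\ell_\varepsilon\to0$ by (3.1). The compactness result yields a limit $\theta$ with all the properties in (3), apart from uniqueness. By Lemma 2.4 it also satisfies $\int_{B_s}t\le Cs^{2+\beta}$.

### Uniqueness

Choose vector fields $X_1,\dots,X_n$ spanning $TM$. Let $\Phi_y$ be the composition of their flows for times $y_1,\dots,y_n$, and set
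$$\theta_\delta=\int_{\mathbb R^n}\Phi_y^*\theta\,\rho_\delta(y)\,dy .$$
These are smooth closed forms in $[\Omega]$, and they converge to $\theta$ in $L^1$.

As in (5.1), $(\Phi_y^*\theta)(X,JX)\ge-C\delta^2\,t\circ\Phi_y$ for unit $X$. The map $y\mapsto\Phi_y(x)$ is a submersion near $0$, so the average of $t\circ\Phi_y$ is $O(\delta^{\beta-2})$. Hence $\theta_\delta^{1,1}\ge-C\delta^\beta\omega$.

Let $\tilde\theta$ be any solution as in (3). Then $\int\theta_\delta\wedge\tilde\theta=\int\sigma$, and Fatou's lemma gives $\int\theta\wedge\tilde\theta\le\int\sigma$. On the other hand, the arithmetic–geometric mean inequality gives $\theta\wedge\tilde\theta\ge\sigma$ pointwise, with equality only where $\theta=\tilde\theta$. So $\theta=\tilde\theta$ almost everywhere. ∎

## 7. Proof of Theorem B

On a complex surface, every taming class has the form $[\omega_0+\psi_0]$, with $\omega_0$ Kähler and $\psi_0$ the real part of a holomorphic $2$-form [LZ, La]. Equation (CY) depends only on the class of $\Omega$. After adding a fixed exact form to all nearby $\Omega$, we may therefore assume $\Omega_0=\omega_0+\psi_0$.

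As $(J,\Omega)\to(J_0,\Omega_0)$, both $N_J$ and $d\omega$ tend to zero. By (3.2), $\|a\|_\infty\to0$ *independently of $F$*. Let $A$ be a constant valid in Lemma 2.1 near $(J_0,\Omega_0)$. Set $\gamma=2A+2$, and choose $\mathcal U$ so that $2\gamma^2\|a\|_\infty^2\le1$ on it. Then (4.1), with $p=2$ and $\varepsilon=0$, gives
$$\int t^3e^{-\gamma u}\le C\int t^2e^{-\gamma u}.$$
Since $u$ is bounded by Proposition 4.1, we get $\|t\|_3\le C$. Proposition 5.2 gives the $C^\infty$ estimates.

For the second statement, take $\Omega_0=\omega_0$ and normalize $\int\sigma=\int\omega_0^2$. Suppose $\theta$ is $J$-compatible, $[\theta]\in H$ and $\theta^2=\sigma$. The harmonic representative of $[\theta]$ is $\Omega=s\omega_0+\psi$, with $\psi$ anti-invariant for $J_0$. For $J$ close to $J_0$ we have $s>0$ and
$$\|\psi\|_2^2=\int\theta\wedge\psi\le C\|J-J_0\|_{C^0}\,s\,\|\psi\|_2,\qquad s^2\int\omega_0^2+\|\psi\|^2_2=\int\omega_0^2 .$$
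Thus $\Omega$ is close to $\omega_0$, independently of $\sigma$, and the estimates apply.

Now use the continuity method along a path from $(J_0,\omega_0^2)$ to $(J,\sigma)$. Openness is (D), and the estimates give closedness. If $\theta_1,\theta_2$ are two solutions, then $\theta_1-\theta_2$ is anti-self-dual for the metric of $\theta_1+\theta_2$. It vanishes by (D). ∎

## 8. Proof of Theorem C

Here $\varepsilon=0$. Write $\|\cdot\|$ for the pointwise norm of the metric $\theta(\cdot,J\cdot)$. On $1$-forms it is uniformly comparable to $|\cdot|_\theta$.

**A global Hardy inequality.** Every solution of (CY), on any $M$, satisfies
$$\int\eta^2t\le C\int\big(\|d\eta\|^2+\eta^2\big). \tag{8.1}$$
To see this, put $\alpha=d^cu+a$ and $W=\eta^2e^{-u/\kappa}$, with $\kappa=1+2\|a\|^2_\infty$. As in Lemma 5.1,
$$\int W(t-2e^F)=\int dW\wedge\alpha\wedge\theta\le\int e^{-u/\kappa}\Big(2\kappa|d\eta|_\theta^2+\frac{\|a\|_\infty^2}{\kappa}\eta^2t\Big).$$
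The last term is absorbed on the left, and $u$ is bounded by Proposition 4.1.

**Setting.** The Kodaira–Thurston manifold has a left-invariant coframe with
$$de^1=de^2=de^3=0,\qquad de^4=e^1\wedge e^2 .$$
Let $E_k$ be the dual frame and put $Z=E_4$. For an invariant vector field $X$, let $\theta_X$ be the form obtained by differentiating the coefficients of $\theta$ along $X$. Since $J$ and $\omega$ are invariant, $\theta_X$ has type $(1,1)$ and $\theta_X\wedge\theta=X(e^F)\,dV$. Its self-dual part for the metric of $\theta$ is therefore bounded, and
$$-\theta_X^2\ge\big(c\|\theta_X\|^2-C\big)\,dV. \tag{8.2}$$

Put $\alpha_X=\iota_X\theta$ and $\nu_X=\iota_Xde^4$. The form $\nu_X$ is closed, and $\nu_Z=0$. Each of $X$, $\alpha_X$, $\nu_X$ has norm at most $C\sqrt t$. Cartan's formula gives
$$d\alpha_X=\theta_X+\nu_X\wedge\alpha_Z .$$
Since $(\nu_X\wedge\alpha_Z)^2=0$ and $d\alpha_Z=\theta_Z$, it follows that
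$$\theta_X^2=d\big[\alpha_X\wedge(\theta_X-\nu_X\wedge\alpha_Z)\big]+2\,\alpha_X\wedge\nu_X\wedge\theta_Z. \tag{8.3}$$

For $0<s\le1$, set
$$T=\int t^{2+s},\qquad I_X=\int t^s\|\theta_X\|^2,\qquad I=\sum_kI_{E_k}.$$
Constants below do not depend on $s$. By (2.5), $\int t^{1+s}\|df\|^2\le CT$.

**Step 1: $I$ is small compared with $T$.** Integrate (8.2) against $t^s$ and use (8.3). For $X=Z$ this gives $I_Z\le C+Cs\sqrt{TI_Z}$, so $I_Z\le C+Cs^2T$. For general $X$ it gives
$$I_X\le C+Cs\sqrt T\big(\sqrt{I_X}+\sqrt T\big)+C\sqrt{TI_Z}.$$
Since $T\ge c$, we conclude
$$I\le C\big(sT+\sqrt T\big). \tag{8.4}$$

**Step 2: $I$ controls $T$.** The equation $d\theta=0$ reads $\sum e^k\wedge\theta_{E_k}+de^4\wedge\alpha_Z=0$. Evaluating on invariant fields $X,Y$ gives
$$d\big(\theta(X,Y)\big)=\iota_X\theta_Y-\iota_Y\theta_X-\big[de^4(X,Y)\,\alpha_Z-\alpha_Z(Y)\,\nu_X+\alpha_Z(X)\,\nu_Y\big].$$
Let $b=\theta(Z,JZ)=\|Z\|^2$, so $b\le Ct$. The bracket has norm at most $Ct\sqrt b$, and it vanishes for $X=Z$. The function $t$ is a constant linear combination of the $\theta(E_i,E_j)$. Hence
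$$\|db\|^2\le Cb\sum\|\theta_{E_k}\|^2,\qquad\|dt\|^2\le Ct\Big(\sum\|\theta_{E_k}\|^2+bt\Big).$$
Apply (8.1), first with $\eta^2=t^sb$ and then with $\eta^2=t^{1+s}$:
$$\int t^{1+s}b\le C\Big(I+s^2T+\int t^{1+s}\Big),\qquad T\le C\Big(I+\int t^{1+s}b+\int t^{1+s}\Big).$$
Together with (8.4), these give
$$T\le C\Big(sT+\sqrt T+\int t^{1+s}\Big).$$
Fix $s$ small. Then $\int t^{2+s}\le C$, and Proposition 5.2 gives the $C^\infty$ estimates.

**Existence.** Suppose $\Omega=\omega$ is compatible with $J$. By Nomizu's theorem [N], harmonic forms for the invariant metric are invariant. Since $b^+=2$, the space $H$ of self-dual harmonic forms is spanned by $\omega$ and an anti-invariant form $\psi$.

Every $J$-compatible $\theta$ satisfies $\theta\wedge\psi=0$. So $[\theta]\in H$ and $\int\theta^2=\int\omega^2$ force $[\theta]=[\omega]$. The continuity method along $(1-\tau)\omega^2+\tau\sigma$ is therefore open by (D) and closed by the estimates. Uniqueness follows as in Section 7. ∎
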